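\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref,url}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\cJ}{\mathcal J}
\newcommand{\dd}{\mathrm d}
\newcommand{\db}{\bar\partial}

\title[Balanced metrics on $S^6$ and $S^3\times S^3$]{On the existence of balanced metrics\\ on $S^6$ and $S^3\times S^3$}
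\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C55, 32J17, 32G05, 14J28}
\keywords{Balanced metrics, six-sphere, circle actions, automorphisms of K3 surfaces}

\begin{document}

\begin{abstract}
We construct complex structures carrying balanced metrics on the six-sphere and on $S^3\times S^3$. It follows that every closed $2$-connected six-manifold admits a balanced metric, and that $S^6$ has a complex structure of algebraic dimension zero. The main tool is a holomorphic surgery along elliptic curves, which we apply to threefolds built from an automorphism of a K3 surface.
\end{abstract}
\maketitle

\section{Introduction}

A Hermitian metric on a complex manifold of complex dimension $n$ is \emph{balanced} if its fundamental form satisfies $\dd\omega^{n-1}=0$. These metrics were studied systematically by Michelsohn \cite{Mic}, who observed that on a compact balanced manifold no complex hypersurface is homologous to zero. A compact balanced manifold with $b_2=0$ therefore contains no complex hypersurface, and all its meromorphic functions are constant.

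The simplest closed six-manifolds with $b_2=0$ are the $2$-connected ones. They are the connected sums $\#_g(S^3\times S^3)$ with $g\geq0$, where $g=0$ stands for $S^6$ \cite{Wall}. For $g\geq 2$ they carry complex structures obtained by conifold transitions, and Fu, Li and Yau \cite{FLY} proved that these are balanced. Two cases were left.

On $S^3\times S^3$, the Calabi--Eckmann complex structures are not balanced \cite{Mic}. Alonso and Salvatore \cite{AS} recorded the existence of a balanced metric on this manifold as an open question, and obtained non-existence results for balanced $\mathrm{SU}(3)$-structures of cohomogeneity one. On $S^6$, the first complex structures were found in 2026 by Alp\"oge and Claude \cite{AC}; see \cite{Engel,LR,Via1,Via2} for other proofs and further examples. To our knowledge, all the complex six-spheres constructed so far are fibred over $\mathbb P^1$. They contain complex surfaces, so they are not balanced; see also \cite{PU}.

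In this paper we settle both cases. We first introduce a surgery on a complex threefold with a circle action. It removes a tubular neighborhood of an elliptic curve and glues in a manifold homotopy equivalent to $S^1\times S^3$. The normal bundle of the curve must satisfy a resonance condition, which involves an integer $k\geq1$ (Definition \ref{def:res}).

\begin{theoremA}
Let $Z$ be a compact complex threefold on which $S^1$ acts by biholomorphisms, and let $E\subset Z$ be a $k$-resonant elliptic curve. Assume that no positive multiple of $k$ is a weight of $H^2(Z,T_Z)$. Then the manifold $M$ obtained by surgery along $E$ admits a complex structure. If moreover $Z$ is balanced and $H^0(Z,\Omega^2_Z)=0$, this complex structure can be chosen to carry a balanced metric.
\end{theoremA}

We then construct threefolds $Z$ for which a single surgery kills both $\pi_1$ and $H_2$. This gives our main result.

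\begin{theoremB}
Each of the manifolds $S^6$ and $S^3\times S^3$ admits a complex structure carrying a balanced metric.
\end{theoremB}

In particular, every closed $2$-connected six-manifold admits a balanced metric, and $S^6$ has a complex structure of algebraic dimension zero. The proof does not use the existence of the earlier complex structures on $S^6$.

Several ingredients come from earlier work. The local model of the surgery is a quotient of a toric deformation in the sense of Altmann \cite{Alt}. It imitates the smoothing of the conifold \cite{Fri} and the quotients of $\mathrm{SL}(2,\C)$ studied in \cite{Ghys,FP}. We pass from formal to actual complex structures by adapting Nelson's proof of Sternberg's linearization theorem \cite{Nel}, and the gluing of positive $(2,2)$-forms is in the spirit of \cite{FLY}. The K3 automorphism is found with the lattice methods of Gross and McMullen \cite{GM,McM1,McM2}, and its mapping torus plays the same role as those of Cappell and Shaneson \cite{CS}. The threefolds $Z$ are analogous to McDuff's manifolds with non-Hamiltonian circle actions \cite{McD}. Dividing a $\C^*$-bundle over a surface by a lifted automorphism is also the starting point of \cite{Engel,Via1}, where the automorphism is a translation of a rational elliptic surface.

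The paper is arranged in four further sections. Section 2 fixes conventions. In Section 3 we study the local model and define the surgery. Theorem A is proved in Section 4, and Theorem B in Section 5.

\section{Preliminary notions}

\subsection{Balanced metrics}
A real $(2,2)$-form $\Psi$ on a complex threefold defines a Hermitian form $\ell\mapsto\Psi\wedge i\ell\wedge\bar\ell$ on $(1,0)$-covectors, with values in the top forms. We call $\Psi$ \emph{positive} or \emph{semipositive} when this Hermitian form is. Every positive $(2,2)$-form is the square of a unique positive $(1,1)$-form \cite{Mic}. Hence a threefold is balanced if and only if it carries a closed positive $(2,2)$-form.

\subsection{Deformations and circle actions}
An almost complex structure close to a given complex structure has $(0,1)$-space $\{W+\mu(W): W\in T^{0,1}\}$, for a unique $T^{1,0}$-valued $(0,1)$-form $\mu$, its \emph{Beltrami form}. It is integrable if and only if
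\begin{equation}\label{eq:MC}
\db\mu+\tfrac12[\mu,\mu]=0 .
\end{equation}
A family $J(t)$ depending on $t\in\C$ defines an almost complex structure $J(t)\oplus i$ on the product with $\C$. Its Nijenhuis tensor is given by the left-hand side of \eqref{eq:MC} and by $\partial\mu/\partial\bar t$.

Let $\rho_\theta$, $\theta\in S^1=\R/\Z$, be a circle action with generator $R$. A tensor or a cohomology class $W$ has \emph{weight} $n$ if $\rho_\theta^*W=e^{2\pi in\theta}W$.

\begin{lemma}\label{lem:weights}
In a smooth family of compact complex manifolds $Z$ with holomorphic circle actions, parametrized by a compact manifold, the weights of $H^2(Z,T_Z)$ are uniformly bounded.
\end{lemma}

\begin{proof}
Choose a smooth family of invariant Hermitian metrics. For a harmonic form $W$ of weight $n$, the elliptic estimate gives $2\pi|n|\,\|W\|_{L^2}=\|\mathcal L_RW\|_{L^2}\leq C\|W\|_{L^2}$, with a uniform constant $C$.
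\end{proof}

\section{Surgery along a resonant elliptic curve}

\subsection{The local model}
Fix integers $a\geq4$ and $k\geq1$, a real number $\kappa$ with $0<\kappa<1/a$, and $\tau\in\C\setminus\R$. Put
\begin{equation}\label{eq:AB}
A=\kappa+\frac{k\tau}{a-1},\qquad B=-a\kappa-\frac{k\tau}{a-1},
\end{equation}
so that $aA+B=k\tau$. Let $N$ be the quotient of $\C^3$ by the group generated by
\[
\gamma_1(w,X,Y)=(w+1,X,Y),\qquad \gamma_\tau(w,X,Y)=(w+\tau,e^{2\pi iA}X,e^{2\pi iB}Y).
\]
It is a vector bundle over $E=\C/(\Z+\tau\Z)$, and the circle acts on it by $\rho_\theta(w,X,Y)=(w+\theta,X,Y)$. We also regard $\gamma_1,\gamma_\tau$ as generators of $\pi_1(E)$.

\begin{definition}\label{def:res}
An invariant elliptic curve in a complex threefold with a holomorphic circle action is \emph{$k$-resonant} if its holomorphic normal bundle is equivariantly isomorphic to $N$, for some $a,\kappa,\tau$ as above. We consider these data to be fixed.
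\end{definition}

The functions
\[
s=e^{2\pi iw/\tau},\qquad x=Xe^{-2\pi iAw/\tau},\qquad y=Ye^{-2\pi iBw/\tau}
\]
identify $\C^3/\langle\gamma_\tau\rangle$ with $\C^*\times\C^2$. Set $u=sx^a$ and $v=y/s$. On $\C^4$, with coordinates $(z_1,\dots,z_4)=(x,y,u,v)$, consider
\[
t=x^ay-uv,\qquad \widetilde\cY=\C^4\setminus\big(\{x=v=0\}\cup\{y=u=0\}\big).
\]
The function $t$ is a submersion on $\widetilde\cY$, and the formulas above identify $\C^*\times(\C^2\setminus\{0\})$ with its zero fibre. Indeed, $s$ is recovered as $u/x^a$ if $x\neq0$, and as $y/v$ if $v\neq0$.

The translations $\rho_\theta$, $\theta\in\R$, extend to diagonal linear maps of $\C^4$. They multiply $|z_j|$ by $e^{\theta\tau'p_j}$, where $\tau'=\operatorname{Re}(2\pi i/\tau)\neq0$ and
\[
(p_1,\dots,p_4)=(-\kappa,\ a\kappa,\ 1-a\kappa,\ a\kappa-1).
\]
Thus $p_j<0$ for $x,v$ and $p_j>0$ for $y,u$. The dilations of the fibres of $N$ extend as $D_\lambda(z_j)=(\lambda^{b_j}z_j)$, $\lambda\in\C^*$, with $(b_1,\dots,b_4)=(1,1,a,1)$. We say that a tensor $W$ has \emph{degree} $m$ if $D_\lambda^*W=\lambda^mW$ for $\lambda>0$. The function $t$ has weight $-k$ and degree
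\[
b\coloneqq a+1 .
\]

We define real functions $\sigma,\vartheta$ on $\widetilde\cY$ by
\begin{equation}\label{eq:sigma}
\sum_j m_j=1,\qquad \sum_jp_jm_j=0,\qquad\text{where } m_j=|z_j|^2e^{-2b_j\sigma-2p_j\vartheta}.
\end{equation}
For fixed $\sigma$, the sum $\sum m_j$ is a strictly convex proper function of $\vartheta$, and its minimum decreases strictly from $\infty$ to $0$ as $\sigma$ increases. So \eqref{eq:sigma} has a unique solution, which is smooth by the implicit function theorem. The map $D_\lambda$ adds $(\log|\lambda|,0)$ to $(\sigma,\vartheta)$, the map $\rho_\theta$ adds $(0,\theta\tau')$, and the set $\{\sigma=\vartheta=0\}$ is compact. Therefore
\[
\cY\coloneqq\widetilde\cY/\langle\rho_1\rangle
\]
is a complex fourfold with a circle action, and $\sigma\colon\cY\to\R$ is proper. In particular $\cY$ is compact modulo dilations. We write $Y_t$ for the fibres of $t\colon\cY\to\C$, so that $Y_0=N\setminus E$.

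\subsection{Forms and vector fields on the model}
The first lemma uses a transverse K\"ahler form of the kind considered in \cite{Mee}.

\begin{lemma}\label{lem:phi}
There is a real $(1,1)$-form $\varphi$ of degree $1/2$ on $\cY$ such that $i\partial\db\varphi$ is positive on every fibre $Y_t$.
\end{lemma}

\begin{proof}
The vector field $H=\sum p_jz_j\partial_{z_j}$ has no zeros and is tangent to the fibres. Its complex flow preserves $\sigma$, and $H\vartheta=1/2$. Hence $\partial\sigma$, $\partial\db\sigma$ and $\partial\db\vartheta$ are horizontal, that is, annihilated by contraction with $H$ and $\bar H$. Applying $i\partial\db$ to the first equation of \eqref{eq:sigma} and using the second, we get
\[
2\Big(\sum_j b_jm_j\Big)\,i\partial\db\sigma=\sum_j i\epsilon_j\wedge\bar\epsilon_j,\qquad
\epsilon_j=e^{-b_j\sigma-p_j\vartheta}\big(\dd z_j-2z_j(b_j\partial\sigma+p_j\partial\vartheta)\big).
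\]
A $(1,0)$-vector annihilated by $\partial\sigma$ and all the $\epsilon_j$ is a multiple of $H$. So for $\nu>0$ the form $i\partial\db e^{\nu\sigma}$ is semipositive with kernel $\C H$. Set
\[
\varphi=e^{\sigma/2}\,i\partial\vartheta\wedge\db\vartheta+K\,e^{\sigma/4}\,i\partial\db e^{\sigma/4}.
\]
On $Y_t$, the second term contributes $K(i\partial\db e^{\sigma/4})^2$ to $i\partial\db\varphi$. This form is semipositive, and its null covectors are those with $\ell(H)=0$. For such an $\ell\neq0$, the first term contributes
\[
i\partial\db e^{\sigma/2}\wedge i\partial\vartheta\wedge\db\vartheta\wedge i\ell\wedge\bar\ell>0,
\]
since the other terms given by the Leibniz rule contain a horizontal $5$-form, and these vanish on $Y_t$. By compactness, a large $K$ gives positivity along $\{\sigma=0\}$. By homogeneity it gives positivity everywhere.
\end{proof}

Fix a Hermitian metric on $\cY$ invariant under all the $D_\lambda$.

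\begin{lemma}\label{lem:liouville}
Every bounded holomorphic $2$-form $\Omega$ on a fibre $Y_c$, $c\in\C$, is zero.
\end{lemma}

\begin{proof}
A holomorphic $2$-form on $Y_0$ extends to $N$ by Hartogs' theorem. Since $\dim E=1$, its homogeneous components have degree at least $1$. If the form is bounded, so are its components, by averaging over $|\lambda|=1$. Hence they vanish.

Let $c\neq0$, and consider the connected manifold $\{(P,\lambda)\in\cY\times\C: t(P)=c\lambda^b\}$, on which $\lambda$ is a submersion. The forms $D_{1/\lambda}^*\Omega$ define a bounded holomorphic relative $2$-form on $\{\lambda\neq0\}$, invariant under dilations. It extends across $\lambda=0$. If it is nonzero, it vanishes there to some finite order $n\geq0$. Dividing by $\lambda^n$ gives a nonzero holomorphic $2$-form of degree $-n$ on $Y_0$, which is impossible.
\end{proof}

\begin{lemma}\label{lem:extend}
Let $\eta\neq0$ be a holomorphic vector field on $N$ of degree $m$ and weight $jk$, with $j\geq0$ an integer. If $j\geq1$, then $m\geq1$. If $m\geq1$, then $\eta|_{Y_0}$ extends to a holomorphic vector field $\tilde\eta$ on $\cY$, of the same degree and weight, with $\tilde\eta(t)=0$.
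\end{lemma}

\begin{proof}
We may assume that $\eta=x^ey^ls^{-n}K$, where $K$ is in the span of $s\partial_s,x\partial_x,y\partial_y$ and $e+l=m$. Here $e,l\geq-1$, and $K$ is a multiple of $x\partial_x$ if $e=-1$. The condition on the weight is $n+eA+lB=-jk\tau$. By \eqref{eq:AB} it reads
\[
l-e=j(a-1),\qquad n=\kappa(al-e).
\]
For $j\geq1$ we get $m\geq a-3\geq1$. Now let $m\geq1$. As $l\geq e$, we have $l\geq1$ and $0<n<l+1/a$. Thus $1\leq n\leq l$.

The vector fields
\[
K_1=u\partial_u-v\partial_v,\qquad K_2=x\partial_x-ay\partial_y,\qquad K_3=v\partial_x+ax^{a-1}y\,\partial_u
\]
on $\C^4$ annihilate $t$. In the coordinates $(s,x,y)$ of the zero fibre they become $s\partial_s$, $x\partial_x-ay\partial_y-as\partial_s$ and $v\partial_x$. If $e\geq0$, we take for $\tilde\eta$ the product of $x^ey^{l-n}v^{n-1}$ with a suitable linear combination of $vK_1$, $vK_2$ and $xK_3$. If $e=-1$, we take a multiple of $y^{l-n}v^{n-1}K_3$. These fields transform under $\rho_\theta$ and $D_\lambda$ as $\eta$ does. In particular they descend to $\cY$.
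\end{proof}

\begin{lemma}\label{lem:H1}
A smooth $\db$-closed $T^{1,0}$-valued $(0,1)$-form on $N$, of degree $m$ and weight $n$, can be written as $\db\zeta-\db\log|s|\otimes\eta$. Here $\zeta$ is a smooth and $\eta$ a holomorphic vector field on $N$, both of degree $m$ and weight $n$.
\end{lemma}

\begin{proof}
The coefficients of the form are polynomial in $X,Y,\bar X,\bar Y$. By Cartan's formula for $\bar X\partial_{\bar X}+\bar Y\partial_{\bar Y}$, the part involving $\bar X,\bar Y$ or their differentials is $\db$-exact. What remains is a $(0,1)$-form on $E$ with values in the bundle whose holomorphic sections are the holomorphic vector fields of degree $m$. The monomials split this bundle into line bundles of degree zero. The nontrivial ones have no cohomology. For a trivial one, $H^1$ is spanned by $\dd\bar w$, which is a constant multiple of $\db\log|s|$. Finally we project onto weight $n$.
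\end{proof}

\subsection{The surgery}\label{sec:surgery}
Choose a smooth function $\chi_0\colon Y_0\to[0,1]$, invariant under $\rho_\theta$ and $D_\lambda$, equal to $1$ near $\{x=0\}$ and to $0$ near $\{y=0\}$. For $P=(s,x,y)\in Y_0$ and $|t|e^{-b\sigma(P)}$ small, define
\[
\Theta(P,t)=\Big(x,\ y,\ sx^a\Big(1-\frac t{x^ay}\Big)^{\chi_0},\ \frac ys\Big(1-\frac t{x^ay}\Big)^{1-\chi_0}\Big)\in Y_t .
\]
Where $0<\chi_0<1$, the ratio $t/x^ay$ is small and we use the principal branch. Near $\{xy=0\}$ the apparent poles cancel. The map $\Theta$ is equivariant, holomorphic in $t$, and equal to the identity for $t=0$. By compactness modulo dilations, it is a diffeomorphism between invariant neighborhoods of $Y_0$ in $Y_0\times\C$ and in $\cY$.

The differences $\sigma(P)-\sigma(\Theta(P,t))$ and $\log|s(P)|-\vartheta(\Theta(P,t))$ are invariant under $\rho_\theta$ and $D_\lambda$. We cut them off invariantly and add them to $\sigma$ and $\vartheta$. This gives functions $\log r$ and $\psi$, with the same transformation laws as $\sigma$ and $\vartheta$, such that
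\begin{equation}\label{eq:rpsi}
r(\Theta(P,t))=r(P),\qquad \psi(\Theta(P,t))=\log|s(P)|
\end{equation}
on a region $\{|t|<c_0r^b\}$. From now on we use $\Theta$ to regard this region as a subset of $Y_0\times\C$. The form $\dd\psi$ is defined on $\cY$ and has degree $0$. Moreover $|t|\leq Cr^b$ on $\cY$.

Let $E\subset Z$ be a $k$-resonant curve in a compact threefold. Identify $E\cup\{r<2\}\subset N$ equivariantly with a tubular neighborhood of $E$, and extend $r$ to an invariant function on $Z\setminus E$ with $r\geq2$ elsewhere. For a small disc $\Delta$, let $\cW$ be the union of
\[
\{r<2,\ t\in\Delta\}\subset\cY\qquad\text{and}\qquad\{|t|<c_0r^b\}\subset(Z\setminus E)\times\Delta,
\]
glued by $\Theta$. It is a smooth manifold with a circle action. The submersion $t\colon\cW\to\Delta$ has zero fibre $Z\setminus E$ and is proper over $\Delta\setminus\{0\}$. Its other fibres are the closed manifolds
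\[
M_t=Z^\circ\cup F,\qquad Z^\circ=\{r\geq1\}\subset Z,\qquad F=Y_t\cap\{r\leq1\}.
\]
We say that their common diffeomorphism type $M$ is obtained by \emph{surgery along $E$}.

\begin{lemma}\label{lem:top}
Suppose that $\pi_1(Z)\cong\Z$ is generated by $\gamma_\tau$, and that $H_2(Z,\Z)$ is generated by $[E]$. Then $M$ is $2$-connected and has the same Euler characteristic as $Z$.
\end{lemma}

\begin{proof}
By \eqref{eq:rpsi}, $F$ is a deformation retract of $Y_t$. For $t\neq0$, the map $(x,v)$ makes $\{x^ay-uv=t\}\subset\widetilde\cY$ a bundle of affine lines over $\C^2\setminus\{0\}$. So $F$ has an infinite cyclic cover homotopy equivalent to $S^3$. Hence $\pi_1(F)=\Z$, $H_2(F)=0$, and $F$ has Euler characteristic zero, as do $E$ and $\partial F$. This proves the last assertion.

The boundary $\partial F$ is an $S^3$-bundle over $E$. The map $\pi_1(\partial F)\to\pi_1(F)$ kills $\gamma_\tau$ and sends $\gamma_1$ to a generator. As $E$ has real codimension $4$, the manifolds $Z^\circ$ and $Z$ have the same $\pi_1$ and $H_2$. By van Kampen's theorem, $M$ is simply connected. In the exact sequence
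\[
H_2(\partial F)\to H_2(Z^\circ)\oplus H_2(F)\to H_2(M)\to H_1(\partial F)\to H_1(Z^\circ)\oplus H_1(F)
\]
the first map is surjective and the last is injective. Thus $H_2(M)=0$.
\end{proof}

\section{Proof of Theorem A}

We first solve the integrability equation as a formal series in $t$. The circle action then allows us to turn the formal solution into a complex structure on $M_t$. In the last step we construct the metric.

All estimates refer to the following atlas. Cover the compact set $\{1\leq r\leq2\}\subset\cY$ by finitely many relatively compact holomorphic charts having $t$ as last coordinate, and take their images under the dilations $D_{2^{-n}}$, $n\geq0$. Add finitely many product charts covering $Z^\circ\times\Delta$. On $\cW^*=\cW\setminus\{t=0\}$, replace the last coordinate by local branches of $\log t$. The transition maps have uniformly bounded derivatives of every order, and each point is the centre of a coordinate ball of fixed radius. The same holds for the induced charts on the fibres of $t$.

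We write $W=O(h)$ if the components of $W$ in these charts, and each of their derivatives, are bounded by a constant times $h$. The notation $O(|t|^\infty)$ means $O(|t|^n)$ for all $n$. For instance, a form of degree $m$ on $\cY$ is $O(r^m)$, and so is a vector field of degree $m$ tangent to the fibres. The generator $R$ of the circle action is $O(1)$, because $R(\log t)=-2\pi ik$. Constants are independent of $t$, and $\Delta$ is shrunk when necessary.

\subsection{The formal solution}
Denote the given complex structures by $J_N$, $J_Z$ and $J_\cY$. Let $\xi$ be a finite sum of holomorphic vector fields of positive integer degrees on $\cY$, with $\xi(t)=0$. Where $r$ is small, define an almost complex structure $\cJ_\xi$ whose $(0,1)$-vectors are
\begin{equation}\label{eq:Jxi}
W-\frac{W\psi}{1+\xi\psi}\,\xi,\qquad W\in T^{0,1}\cY .
\end{equation}
It is integrable, since it is locally the pull-back of $J_\cY$ by $P\mapsto\exp(\psi(P)\xi)P$. The function $t$ is $\cJ_\xi$-holomorphic. On $\{|t|<c_0r^b\}$ the vector $\partial/\partial\bar t$ has type $(0,1)$, by \eqref{eq:rpsi} and because $\Theta$ is holomorphic in $t$. Hence $\cJ_\xi=J_\xi(t)\oplus i$ there, for a family of complex structures $J_\xi(t)$ whose Beltrami forms are holomorphic in $t$. The Beltrami form of $J_\xi(0)$ relative to $J_N$ is
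\begin{equation}\label{eq:Jxi0}
-\frac{\db\log|s|\otimes\xi}{1+\xi\log|s|}.
\end{equation}

We shall also use formal series $\xi=\sum_{m\geq1}\xi_m$, where $\xi_m$ has degree $m$. In every expansion below, each term depends on only finitely many $\xi_m$. The Taylor series along $E$ of a smooth tensor will be ordered by degree.

\begin{lemma}\label{lem:step0}
The equivariant tubular neighborhood of $E$ and a formal series $\xi$ of weight $0$ can be chosen so that $J_\xi(0)$ is the Taylor series of $J_Z$ along $E$.
\end{lemma}

\begin{proof}
Since $N$ is the holomorphic normal bundle, $D_\lambda^*J_Z\to J_N$ as $\lambda\to0$. So the Beltrami form of $J_Z$ relative to $J_N$ has only terms of degree at least $1$. Suppose that it agrees with \eqref{eq:Jxi0} in degrees less than $m$, where $m\geq1$. Both forms satisfy \eqref{eq:MC}, so the degree $m$ part of their difference is $\db$-closed. By Lemma \ref{lem:H1}, it equals $\db\zeta-\db\log|s|\otimes\eta$, with $\zeta,\eta$ of weight $0$.

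We remove the first term by composing the tubular neighborhood map with the time-one flow of $\pm(\zeta+\bar\zeta)$. We remove the second by replacing $\xi$ with $\xi+\tilde\eta$, using Lemma \ref{lem:extend}. Lower degrees are unaffected. The successive changes of the tubular neighborhood converge as Taylor series along $E$. By Borel's lemma and averaging, the limit is the Taylor series of an equivariant diffeomorphism defined near $E$. After a dilation, the new identification is defined on $\{r<2\}$.
\end{proof}

We fix this tubular neighborhood, and from now on take Beltrami forms and $\db$ relative to $J_Z$. For a finite sum $\xi$, the Beltrami form of $J_\xi(t)$ is a smooth function of $r\geq0$, of $t/r^b$ and of the angular variables, and it is holomorphic in $t/r^b$. Its Taylor series in $r$ and $t/r^b$ has the form
\begin{equation}\label{eq:double}
\sum_{j,m\geq0}t^j\mu^\xi_{j,m},
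\end{equation}
where $\mu^\xi_{j,m}$ is a smooth tensor of degree $m-jb$ on $N\setminus E$. The series \eqref{eq:double} is also defined for formal $\xi$, and it solves \eqref{eq:MC} formally. If $\xi$ has weight $0$, then $\mu^\xi_{j,m}$ has weight $jk$. For the series $\xi$ of Lemma \ref{lem:step0}, all the $\mu_{0,m}^\xi$ vanish.

\begin{proposition}\label{prop:formal}
There are a formal series $\xi$ of weight $0$, with $\mu^\xi_{0,m}=0$ for all $m$, and smooth $T^{1,0}$-valued $(0,1)$-forms $\mu_j$ of weight $jk$ on $Z\setminus E$, $j\geq1$, such that:
\begin{enumerate}
\item $\sum_{j\geq1}t^j\mu_j$ is a formal solution of \eqref{eq:MC};
\item $\mu_j-\sum_{m<n}\mu^\xi_{j,m}=O(r^{n-jb})$ near $E$, for all $j$ and $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
We start with the series $\xi$ of Lemma \ref{lem:step0}. Suppose that $\mu_1,\dots,\mu_{j-1}$ satisfy (2) and solve \eqref{eq:MC} modulo $t^j$. By Borel's lemma there is a form $\mu_j'$ of weight $jk$ satisfying (2). The form
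\[
o=\db\mu_j'+\tfrac12\sum_{0<l<j}[\mu_l,\mu_{j-l}]
\]
is $\db$-closed by the Jacobi identity. It vanishes to infinite order along $E$, because \eqref{eq:double} solves \eqref{eq:MC}. So it extends to a smooth closed form of weight $jk$ on $Z$. By the hypothesis on $H^2(Z,T_Z)$, we have $o=-\db\nu$, with $\nu$ smooth on $Z$ and of weight $jk$. The Taylor series of $\nu$ along $E$ is $\db$-closed.

We now absorb this Taylor series into $\xi$. Let $\eta$ be a formal series of holomorphic vector fields of weight $jk$ on $N$. By Lemma \ref{lem:extend}, its terms have positive degree and it has an extension $\tilde\eta$. Let $\mathcal P(\eta)$ be the derivative at $\varepsilon=0$ of the Beltrami form of $J_{\xi+\varepsilon\tilde\eta}(0)$. By \eqref{eq:Jxi0}, it is the Taylor series of a smooth form along $E$, and its lowest term is that of $-\db\log|s|\otimes\eta$. It is $\db$-closed, as we see by differentiating \eqref{eq:MC}. Replacing $\xi$ with $\xi+t^j\tilde\eta$ adds $\mathcal P(\eta)$ to the coefficient of $t^j$ in \eqref{eq:double}, and leaves the earlier coefficients unchanged.

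The lowest term of a $\db$-closed Taylor series is closed for the operator $\db$ of $J_N$. Applying Lemma \ref{lem:H1} degree by degree, we can therefore write the Taylor series of $\nu$ as $\db\zeta+\mathcal P(\eta)$, with $\zeta$ and $\eta$ of weight $jk$. Realize $\zeta$ by a smooth vector field of weight $jk$ on $Z$, set $\mu_j=\mu_j'+\nu-\db\zeta$, and replace $\xi$ with $\xi+t^j\tilde\eta$. This completes the inductive step. The correction $t^j\tilde\eta$ has weight $0$ and all its terms have degree greater than $jb$, so the corrections converge as formal series.
\end{proof}

\subsection{The complex structure}
Put $r_t=|t|^{1/(2b)}$. On $\{r\geq r_t\}$ we have $|t|/r^b\leq|t|^{1/2}$, so this part of $M_t$ is identified with a subset of $Z$.

\begin{proposition}\label{prop:J}
For small $t\neq0$, the manifold $M_t$ has a complex structure $J_t$ such that
\begin{equation}\label{eq:Jt}
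J_t=J_\cY+O(r)\ \text{ on }\{r\leq1\},\qquad J_t=J_Z+O(|t|^{1/2})\ \text{ on }\{r\geq r_t\}.
\end{equation}
\end{proposition}

\begin{proof}
We first build an approximate solution on $\cW^*$. On $\{r\geq r_t\}$ we have $t^j\mu_j=O(|t|^{j/2})$, and on $\{r\leq2r_t\}$ we have $\xi_m=O(r_t^m)$. Using cut-off functions of $|t|$, as in Borel's lemma, we form asymptotic sums $\hat\mu$ of $\sum t^j\mu_j$ and $\hat\xi$ of $\sum\xi_m$ on these two regions. On the first, $\hat\mu$ defines an almost complex structure of the form $J(t)\oplus i$. On the second, we use \eqref{eq:Jxi} with $\hat\xi$ in place of $\xi$. Comparison with finite truncations shows that both Nijenhuis tensors are $O(|t|^\infty)$.

On the overlap $\{r_t\leq r\leq2r_t\}$ both structures have the form $J(t)\oplus i$. By Proposition \ref{prop:formal}(2), both Beltrami forms have the asymptotic expansion \eqref{eq:double}, whose general term is $O(|t|^{j/2}r_t^m)$. Hence they differ by $O(|t|^\infty)$. We interpolate between them with a cut-off function of $r/r_t$. The result is a circle-invariant almost complex structure $\cJ=O(1)$ on $\cW^*$, for which $t$ is holomorphic, and whose Nijenhuis tensor satisfies
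\[
\mathcal N_\cJ=O(|t|^\infty).
\]
Its restrictions to the fibres satisfy \eqref{eq:Jt}. For the first estimate on $\{r_t\leq r\leq1\}$, use $J_Z=J_N+O(r)$, $J_\cY=J_N+O(|t|/r^b)$ and $|t|^{1/2}\leq r$.

Now consider the vector field $V=-\cJ R/(2\pi k)$. We have $V=O(1)$ and $V(t)=-t$. As $t$ is proper over $\Delta\setminus\{0\}$, the flow $\Phi_T$ of $V$ exists for all $T\geq0$, and $t\circ\Phi_T=e^{-T}t$. Since $\mathcal L_R\cJ=0$, the identity $\mathcal N_\cJ(R,\cdot)=\mathcal L_{\cJ R}\cJ-\cJ\mathcal L_R\cJ$ gives
\[
\mathcal L_V\cJ=O(|t|^\infty).
\]
By Gronwall's inequality, pull-back by $\Phi_T$ increases the $C^l$ norm of a tensor of a given type by a factor at most $C_le^{C_lT}$. So if $W=O(|t|^\infty)$, then at the points of $M_t$
\begin{equation}\label{eq:flow}
|\Phi_T^*W|_{C^l}\leq C_{l,n}\,e^{(C_l-n)T}|t|^n\qquad\text{for all } l,n .
\end{equation}
It follows that
\[
\cJ_\infty\coloneqq\lim_{T\to\infty}\Phi_T^*\cJ=\cJ+\int_0^\infty\Phi_T^*(\mathcal L_V\cJ)\,\dd T
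\]
exists in the $C^\infty$ topology, and that $\cJ_\infty=\cJ+O(|t|^\infty)$. It is an almost complex structure for which $t$ is holomorphic. Its Nijenhuis tensor is the limit of $\Phi_T^*\mathcal N_\cJ$, which is zero by \eqref{eq:flow}. By the Newlander--Nirenberg theorem, $J_t=\cJ_\infty|_{M_t}$ is a complex structure, and it satisfies \eqref{eq:Jt}.
\end{proof}

This proves the first assertion of Theorem A.

\subsection{The balanced metric}
Assume now that $Z$ is balanced and that $H^0(Z,\Omega_Z^2)=0$. Give $(M_t,J_t)$ a Hermitian metric which is $O(1)$ together with its inverse. Local elliptic estimates then hold uniformly in $t$. Since $r\geq c|t|^{1/b}$ on $M_t$, the volume of $M_t$ is at most $C\log(1/|t|)$.

\begin{lemma}\label{lem:gap}
For small $t$, the lowest eigenvalue of the $\db$-Laplacian $\square$ on $(1,3)$-forms of $M_t$ is at least $c/\log(1/|t|)$.
\end{lemma}

\begin{proof}
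The conjugate-linear Hodge star commutes with $\square$, so we may work with $(2,0)$-forms. We claim that for small $t$ they satisfy
\begin{equation}\label{eq:sup}
\sup|\Omega|\leq C\sup|\db\Omega| .
\end{equation}
Otherwise there are $t_n\to0$, forms $\Omega_n$ and points $P_n\in M_{t_n}$ with $|\Omega_n(P_n)|=\sup|\Omega_n|=1$ and $\sup|\db\Omega_n|\to0$. By elliptic estimates, the $\Omega_n$ are equicontinuous in our charts. We pass to a subsequence.

If $r(P_n)$ is bounded below, the $\Omega_n$ converge to a nonzero holomorphic $2$-form on $Z\setminus E$. It extends to $Z$ by Hartogs' theorem, contrary to the hypothesis. If $r(P_n)\to0$, we apply the dilations $D_{1/r(P_n)}$. The bounded sequence $t_n/r(P_n)^b$ may be assumed to converge to some $c'\in\C$. By \eqref{eq:Jt}, we obtain in the limit a nonzero bounded holomorphic $2$-form on $Y_{c'}$, contrary to Lemma \ref{lem:liouville}. This proves \eqref{eq:sup}.

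If $\Omega$ is an eigenform with eigenvalue $e\leq1$, then $\square\db\Omega=e\,\db\Omega$, so
\[
\sup|\db\Omega|^2\leq C\|\db\Omega\|_{L^2}^2=Ce\|\Omega\|^2_{L^2}\leq Ce\operatorname{Vol}(M_t)\sup|\Omega|^2 .
\]
Together with \eqref{eq:sup}, this gives the lemma.
\end{proof}

Let $\Psi_Z$ be a closed positive $(2,2)$-form on $Z$. A smooth $4$-form near $E$ is $O(r^2)$, because $E$ has real dimension $2$. The radial homotopy formula therefore gives $\Psi_Z=\dd\Gamma$ on $\{r\leq1\}$, with $\Gamma=O(r^2)$. Fix a smooth $\chi\colon\R\to[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define a closed real $4$-form $\Psi'$ on $M_t$ as $\dd(\chi(r/r_t)\Gamma)$ on $\{r\leq1\}$, and as $\Psi_Z$ elsewhere. Then
\[
\Psi'=\chi(r/r_t)\Psi_Z+O(|t|^{1/b}).
\]
By \eqref{eq:Jt}, $\Psi'$ differs by $O(|t|^{1/b})$ from a semipositive $(2,2)$-form for $J_t$, which is uniformly positive on each fixed region $\{r\geq r_1\}$.

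Next let $\varphi$ be as in Lemma \ref{lem:phi}, and put
\[
\Psi''=i\partial\db\big((1-\chi(2r))\,\varphi^{1,1}\big),
\]
where the type decomposition and the operators refer to $J_t$. This is a closed real $(2,2)$-form on $M_t$, and it is $O(1)$. By \eqref{eq:Jt}, on $\{r\leq1/2\}$ it differs by $O(r^{3/2})$ from the positive form of degree $1/2$ in Lemma \ref{lem:phi}. So there is an $r_1>0$, independent of $t$, such that the eigenvalues of $\Psi''$ are at least $cr^{1/2}$ on $\{r\leq r_1\}$.

Fix $\varepsilon>0$ so small that $\Psi'$ dominates $\varepsilon\Psi''$ on $\{r\geq r_1\}$, and let $\Psi=\Psi'+\varepsilon\Psi''$. Recalling that $r\geq c|t|^{1/b}$, we obtain for small $t$
\[
\dd\Psi=0,\qquad \Psi^{2,2}\geq c|t|^{1/(2b)},\qquad \Psi^{1,3}=O(|t|^{1/b}).
\]
The $(1,2)$-form $\Xi=\db^*\square^{-1}\Psi^{1,3}$ satisfies $\db\Xi=\Psi^{1,3}$. By Lemma \ref{lem:gap}, the volume bound and local elliptic estimates,
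\[
\Xi=O\big(|t|^{1/b}\log^{3/2}(1/|t|)\big).
\]
Hence $\Psi-\dd(\Xi+\bar\Xi)$ is a closed real form of type $(2,2)$, and it is positive for small $t$. The proof of Theorem A is complete. \qed

\section{Proof of Theorem B}

\subsection{An automorphism of a K3 surface}
For the standard facts on K3 surfaces used here, we refer to \cite{Huy}.

\begin{proposition}\label{prop:K3}
There are a projective K3 surface $\Sigma$ and an automorphism $f$ of $\Sigma$ with the following properties.
\begin{enumerate}
\item The map $1-f^*$ is invertible on $H^2(\Sigma,\Z)$ and on $\operatorname{NS}(\Sigma)$.
\item There are $v_\pm\in\operatorname{NS}(\Sigma)\otimes\R$ with $f^*v_\pm=\lambda^{\pm1}v_\pm$, $\lambda>1$, such that $\R_{>0}v_++\R_{>0}v_-$ consists of K\"ahler classes. No nonzero element of $\operatorname{NS}(\Sigma)$ is orthogonal to $v_+$ or to $v_-$.
\item The map $f$ multiplies the holomorphic $2$-form $\Omega_\Sigma$ by a root of unity $\delta\neq1$. It has a fixed point $p$ with multipliers $\alpha,\beta$ such that $|\alpha|>1$ and $\alpha\beta=\delta$.
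\item The set $\Sigma\setminus\{p\}$ contains a smooth rational curve and a smooth elliptic curve.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The lattice.} In this proof $x$ is an indeterminate and $y=x+x^{-1}$. Let
\[
Q_1=y(y^2-1)(y^2-4)-1,\qquad Q_2=y(y+1)(y^2-2)(y^2-4)+1 .
\]
Their roots are, to two decimals,
\begin{align*}
Q_1&:\quad -1.95,\ -1.15,\ 0.28,\ 0.79,\ 2.04,\\
Q_2&:\quad -1.91,\ -1.65,\ -0.73,\ -0.15,\ 1.47,\ 1.98 .
\end{align*}
The polynomial $Q_1$ has discriminant $38569$. It is irreducible, since it reduces to $y^5-y-1$ modulo $5$. Thus $P_1=x^5Q_1=x^{10}-x^6-x^5-x^4+1$ is irreducible, with two real roots $\lambda^{\pm1}$, $\lambda>1$, and eight roots on the unit circle. The polynomial $P_2=x^6Q_2$ is the $42$nd cyclotomic polynomial. Set
\[
c_1=-y(y^2+y-1)(y^2+y-3),\qquad c_2=-(y+1)(y^2-y-1)(y^2+y-3).
\]
On $\Lambda_j=\Z[x]/(P_j)$, with the involution $\bar x=x^{-1}$, consider the form
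\[
\langle g,h\rangle=\operatorname{Tr}_{\Q(x)/\Q}\frac{c_j\,g\bar h}{Q_j'(y)} .
\]
Multiplication by $x$ is an isometry. By Euler's formula for the trace dual of a monogenic order, the lattice $\Lambda_j$ is even and its dual is $c_j^{-1}\Lambda_j$. Here we use that $x-x^{-1}$ is a unit, since $|P_j(\pm1)|=1$.

Each root of $Q_j$ in $(-2,2)$ contributes a definite plane, with the sign of $c_j/Q_j'$ at that root. From the list of roots, this sign is always negative, except at the root $y_0=-2\cos(2\pi/21)\approx-1.91$ of $Q_2$. The last root of $Q_1$ contributes a hyperbolic plane, spanned by isotropic eigenvectors $v_\pm$ with eigenvalues $\lambda^{\pm1}$ and $\langle v_+,v_-\rangle>0$. So $\Lambda_1$ has signature $(1,9)$ and $\Lambda_2$ has signature $(2,10)$.

A direct computation gives
\begin{gather*}
Q_1\equiv1-y \pmod{y^2+y-1},\qquad Q_2\equiv-1-y\pmod{y^2-y-1},\\
Q_1\equiv-Q_2\equiv3y-7\pmod{y^2+y-3}.
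\end{gather*}
It follows that $c_j$ is a unit times $y^2+y-3$, and that $\Z[y]/(Q_j,c_j)=\mathbb F_{43}$, with $y=31$. Both discriminant groups are therefore isomorphic to $\mathbb F_{43}[x]/\big((x-5)(x-26)\big)$. In each of them the two eigenlines of $x$ are isotropic and dual to each other. Rescaling one eigenvector, we find an isomorphism between the two groups which commutes with $x$ and reverses the sign of the pairing. Its graph defines a unimodular overlattice $\Lambda$ of $\Lambda_1\oplus\Lambda_2$, which is even because the index is odd. Having signature $(3,19)$, $\Lambda$ is the K3 lattice. It carries an isometry $x$ with characteristic polynomial $P_1P_2$, so that
\begin{equation}\label{eq:trace}
\det(1-x)=-1,\qquad \operatorname{tr}x=-1 .
\end{equation}

\emph{The automorphism.} Let $g\in\Lambda_1$ satisfy $\langle g,g\rangle=-2$. The element $h=c_1g\bar g/Q_1'(y)$ of the quintic field $\Q(y)$ has trace $-1$, and it is negative at the four roots of $Q_1$ in $(-2,2)$. If it were also negative at the fifth, the inequality of arithmetic and geometric means would bound the absolute value of its norm by $5^{-5}$. But this absolute value is at least $43/38569>5^{-5}$. So $h$ is positive at the fifth root, which means that the projection of $g$ to the span of $v_\pm$ has positive square. Hence $g^\perp$ does not meet the quadrant $\R_{>0}v_++\R_{>0}v_-$.

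Let $\delta+\delta^{-1}=y_0$. By surjectivity of the period map, there is a marked K3 surface $\Sigma$ whose $H^{2,0}$ is the $\delta$-eigenline of $x$. As $P_2$ is irreducible, $\operatorname{NS}(\Sigma)=\Lambda_1$, and $\Sigma$ is projective. We have just shown that the quadrant lies in one Weyl chamber, so we can choose the marking to make it consist of K\"ahler classes. Since $x$ preserves the quadrant, the Torelli theorem gives an automorphism $f$ with $f^*=x$. Now (1) follows from \eqref{eq:trace}, and the last part of (2) from the irreducibility of $P_1$.

\emph{The fixed point.} By (1), $f$ fixes no curve. Its Lefschetz number is $2+\operatorname{tr}x=1$, so it has exactly one fixed point $p$, which is nondegenerate. The multipliers satisfy $\alpha\beta=\delta$, and the holomorphic Lefschetz formula \cite{AB} reads $(1-\alpha)(1-\beta)(1+\bar\delta)=1$. Therefore
\[
\frac\alpha\beta+\frac\beta\alpha+2=\frac{(1+y_0)^2}{2+y_0}>4 .
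\]
Thus $|\alpha|\neq|\beta|$, which proves (3).

\emph{The curves.} The even indefinite lattice $\Lambda_1$ has rank $10$, and its discriminant group has two generators. By \cite[Corollary 1.13.5]{Nik} it splits off a unimodular hyperbolic plane. So $\Sigma$ has an elliptic fibration, with fibre class $\mathsf F$ and a section $\mathsf O$. A general fibre avoids $p$. It remains to find a smooth rational curve disjoint from $\mathsf O$, since then one of the two avoids $p$.

If some fibre is reducible, we take a component which does not meet $\mathsf O$. Otherwise $\{\mathsf F,\mathsf O\}^\perp\subset\Lambda_1$ contains no vector of square $-2$. It is an even negative definite lattice of rank $8$ and determinant $43^2$. The Hermite constant in rank $8$ is $2$ \cite{CSl}, and $2\cdot43^{1/4}<6$, so this lattice contains a vector $g$ of square $-4$. The class $\mathsf O+2\mathsf F+g$ has square $-2$ and degree $1$ on $\mathsf F$. By Riemann--Roch it is the sum of a section and $n\geq0$ fibres, and its square forces $n=0$. This section has intersection number $0$ with $\mathsf O$, so it is disjoint from $\mathsf O$.
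\end{proof}

\subsection{The threefolds \texorpdfstring{$Z_\varepsilon$}{Z}}
Let $C\subset\Sigma\setminus\{p\}$ be a smooth connected curve. By Proposition \ref{prop:K3}(1), there is a line bundle $L$ with
\[
\mathcal O(C)\cong L\otimes f^*L^{-1}.
\]
We have $0<C\cdot v_\pm=(1-\lambda^{\mp1})\,L\cdot v_\pm$. So $L\cdot v_+>0>L\cdot v_-$, and $L$ has degree zero with respect to some K\"ahler class. Let $\omega_\Sigma$ be the Ricci-flat K\"ahler form in this class. Choose a Hermitian metric on $L$ whose curvature has zero wedge product with $\omega_\Sigma$, and give $f^*L$ the pull-back metric.

Let $s_C$ be a section of $L\otimes f^*L^{-1}$ with divisor $C$. For $\varepsilon\in\C^*$ with $\sup|\varepsilon s_C|<1$, the threefold
\[
\mathcal B_\varepsilon=\{(U,V)\in L\oplus f^*L^{-1}: UV=\varepsilon s_C\}
\]
is smooth and quasi-projective. Its open subsets $\{U\neq0\}$ and $\{V\neq0\}$ are identified, by $U$ and $V^{-1}$, with the complements $L^\times$ and $(f^*L)^\times$ of the zero sections. The compact subset $\{|U|\leq1,\ |V|\leq1\}$ has two disjoint boundary components, $\{|V|=1\}$ and $\{|U|=1\}$. We glue the first to the second by the natural biholomorphism $(f^*L)^\times\to L^\times$ covering $f$. This map sends the side $|V|<1$ to the side $|U|>1$, so the result is a compact complex threefold $Z=Z_\varepsilon$.

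The action $z\cdot(U,V)=(zU,z^{-1}V)$ is compatible with the gluing and induces a holomorphic $\C^*$-action on $Z$. We let $\rho_\theta$ be the action of $z=e^{2\pi i\theta}$. Its fixed set is the curve $\{U=V=0\}$, which we identify with $C$. The normal weights along $C$ are $\pm1$, and the circle acts freely elsewhere.

The fibre over $p$ closes up to an elliptic curve $E\subset Z$. Since $s_C(p)\in L_p\otimes L_p^{-1}=\C$ is nonzero, we can put $q=(\varepsilon s_C(p))^{-1}$. Then $E=\C^*/q^\Z$, and its normal bundle is
\begin{equation}\label{eq:normal}
(\C^*\times\C^2)\big/\big((U,X,Y)\sim(qU,\alpha X,\beta Y)\big),
\end{equation}
with the circle rotating $U$.

\begin{lemma}\label{lem:Ztop}
The group $\pi_1(Z)$ is infinite cyclic, generated by any loop in $E$ which lifts to a path from $U$ to $qU$. The group $H_2(Z,\Z)$ is generated by $[E]$. The Euler characteristic of $Z$ equals that of $C$.
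\end{lemma}

\begin{proof}
The last claim holds because $C$ is the fixed set of the circle action. The projection to $\Sigma$ and the function $|U|^2-|V|^2$ identify $Z/S^1$ with the mapping torus $\Sigma_f$ of $f$. We have $\pi_1(\Sigma_f)=\Z$, and $H_2(\Sigma_f)=0$ by Proposition \ref{prop:K3}(1).

Let $G=\Sigma_f\setminus C$. As $C$ has codimension $3$ in $\Sigma_f$, we have $\pi_1(G)=\Z$, and $H_2(G)$ is generated by a small sphere linking $C$. Over this sphere, the circle bundle $Z\setminus C\to G$ is the Hopf fibration. Hence the fibre is null-homotopic and $\pi_1(Z\setminus C)=\pi_1(G)$. For the same reason, the last map in the Gysin sequence
\[
H_1(G)\to H_2(Z\setminus C)\to H_2(G)\to H_0(G)
\]
is injective. So $H_2(Z\setminus C)$ is generated by the torus lying over a generator of $H_1(G)$, and $E$ is such a torus. Finally, removing $C$ from $Z$ changes neither $\pi_1$ nor $H_2$.
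\end{proof}

\begin{lemma}\label{lem:Zbal}
The threefold $Z$ is balanced, and $H^0(Z,\Omega^2_Z)=0$.
\end{lemma}

\begin{proof}
The inclusion of the unit circle bundle of $L$ extends to a $\C^*$-equivariant local biholomorphism $\pi\colon L^\times\to Z$. Its image is $Z\setminus C$, since every nontrivial orbit meets $\{|U|=1\}$ or $\{|V|=1\}$.

Let $\omega_{\mathcal B}$ be a K\"ahler form on $\mathcal B_\varepsilon$, and let $\chi_C$ be a cut-off function equal to $1$ near $C$ and supported in $\{|U|<1,\ |V|<1\}$. The closed $(2,2)$-form
\[
\Psi_0=i\partial\db\big(\chi_C(|U|^2+|V|^2)\big)\wedge\omega_{\mathcal B}
\]
is positive along $C$, where the first factor is semipositive of rank $2$. So it is positive outside some compact set $\mathcal K\subset Z\setminus C$.

On $L^\times$, put $h=\log|U|$. Then $\partial\db h\wedge\omega_\Sigma=0$ by the choice of the metric. Hence, for any compactly supported function $\chi_1\geq0$ on $\R$, the form
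\[
\chi_1(h)\,i\partial h\wedge\db h\wedge\omega_\Sigma
\]
is closed, semipositive and compactly supported. Its push-forward $\Psi_1$ by $\pi$ is a smooth closed semipositive $(2,2)$-form on $Z$. Take $\chi_1>0$ on a sufficiently long interval. Then, at the points of $\mathcal K$, the form $\Psi_1$ is positive on the nonzero covectors which annihilate the orbit direction.

Since $|\delta|=1$, the pull-back of $\Omega_\Sigma\wedge\bar\Omega_\Sigma$ to $\mathcal B_\varepsilon$ is compatible with the gluing. It defines a closed semipositive form $\Psi_2$ on $Z$. On $Z\setminus C$, its null covectors are exactly those which annihilate the orbit direction. Thus $\Psi_1+\Psi_2$ is positive on $\mathcal K$, and $\Psi_0+K(\Psi_1+\Psi_2)$ is closed and positive on $Z$ for large $K$.

Now let $\Omega$ be a holomorphic $2$-form on $Z$. We may assume that it has some weight $n$. The contraction of $\pi^*\Omega$ with the generator of the action is a holomorphic section of $\Omega^1_\Sigma\otimes L^{-n}$. This bundle is Hermite--Einstein of degree zero, so the section is parallel \cite{Kob}. It vanishes because $\omega_\Sigma$ has holonomy $\mathrm{SU}(2)$. Thus $\pi^*\Omega$ is a section of $\Omega^2_\Sigma\otimes L^{-n}\cong L^{-n}$. For $n\neq0$ this line bundle is nontrivial of degree zero, so $\Omega=0$. For $n=0$, the form $\Omega$ is induced by a constant multiple of $\Omega_\Sigma$. As $\delta\neq1$, compatibility with the gluing forces the constant to vanish.
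\end{proof}

\subsection{Conclusion}
It remains to choose $\varepsilon$ so that $E$ is $k$-resonant with $k$ large. Write $\alpha=e^{2\pi iA}$ and $\delta=e^{-2\pi i\theta_0}$, with $0<\theta_0<1$. Note that $A\notin\R$. Fix an integer $m\geq3$ so large that $Z_\varepsilon$ is defined whenever $|q|=|\alpha|^m$. These values of $\varepsilon$ form a circle. By Lemma \ref{lem:weights}, the weights of $H^2(Z_\varepsilon,T_{Z_\varepsilon})$ are bounded on this circle by some $k_0$.

Choose an integer $k>\max(k_0,0)$ so large that $\theta_0<mk/(mk+1)$, and put
\[
a=mk+1,\qquad \kappa=\frac{\theta_0}{a-1},\qquad \tau=m(A-\kappa).
\]
Then $a\geq4$, $0<\kappa<1/a$ and $\tau\notin\R$. The first formula of \eqref{eq:AB} holds, and the second defines a number $B$ with $A+B=-\theta_0$, so that $e^{2\pi iB}=\beta$. Since $|e^{2\pi i\tau}|=|\alpha|^m$, there is an $\varepsilon$ on our circle with $q=e^{2\pi i\tau}$. The substitution $U=e^{2\pi iw}$ identifies \eqref{eq:normal} equivariantly with $N$. So $E\subset Z_\varepsilon$ is $k$-resonant, and no positive multiple of $k$ is a weight of $H^2(Z_\varepsilon,T_{Z_\varepsilon})$.

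By Lemma \ref{lem:Zbal} and Theorem A, the manifold $M$ obtained by surgery along $E$ has a complex structure carrying a balanced metric. By Lemmas \ref{lem:top} and \ref{lem:Ztop}, it is $2$-connected with Euler characteristic $2-2g$, where $g$ is the genus of $C$. Hence $M$ is diffeomorphic to $\#_g(S^3\times S^3)$ \cite{Wall}. The two curves of Proposition \ref{prop:K3}(4) give $S^6$ and $S^3\times S^3$. This proves Theorem B. \qed

\begin{corollary}
Every closed $2$-connected smooth six-manifold admits a complex structure carrying a balanced metric. Such a complex structure has no compact complex surfaces and no nonconstant meromorphic functions. In particular, $S^6$ admits a complex structure of algebraic dimension zero.
\end{corollary}

\begin{proof}
Theorem B covers $g=0,1$, and \cite{FLY} covers $g\geq2$. Since $b_4=0$, the form $\omega^2$ is exact, whereas its integral over a compact complex surface would be positive. The poles of a nonconstant meromorphic function would form such a surface.
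\end{proof}

\begin{remark}
The balanced $\mathrm{SU}(3)$-structures of \cite{AS} also include a holomorphic volume form. No complex structure on $S^6$ has one, because $b_3(S^6)=0$. Theorem B does not decide whether $S^3\times S^3$ admits a complex structure with both a balanced metric and a holomorphic volume form.
\end{remark}

\end{document}
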